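\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\PP}{\mathbf P}
\newcommand{\EE}{\mathbf E}
\newcommand{\one}{\mathbf 1}
\newcommand{\nn}{\mathbf n}
\newcommand{\CC}{\mathcal C}
\newcommand{\BB}{\mathcal B}
\newcommand{\En}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\capa}{cap}
\newcommand{\step}[2]{\par\smallskip\noindent\emph{Step #1. #2.}}

\begin{document}

\title[The Lupu--Werner metric in dimensions 3, 4 and 5]{The scaling limit of the Lupu--Werner metric in dimensions three, four and five}
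\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Lupu and Werner defined a random pseudo-metric on an electrical network, in which the length of a path is the local time at zero of the cable Gaussian free field along it. We prove that on $\Z^d$, $d\in\{3,4,5\}$, this pseudo-metric has a scaling limit, jointly with the sign clusters of the field. The limit is a M\"obius covariant metric on the continuum clusters of Cai and Ding. It is a first-passage percolation on their contact graph, with exponential weights whose rates are explicit functions of the clusters. Its geodesics are unique and visit finitely many clusters, and it is not determined by the clusters. The main step is to show that discrete geodesics avoid small clusters. For this we use an identity in law between metric balls and clusters.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

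\section{Introduction}

\subsection{Overview}

The \emph{cable system} of an electrical network is obtained by replacing each edge with a segment whose length is its resistance. The Gaussian free field (GFF) extends to a continuous function on the cable system. Lupu \cite{Lu} showed that the sign clusters of this function are the clusters of a loop soup of intensity $1/2$. Along each segment the field is a Brownian bridge, so it has a local time at zero. Lupu and Werner \cite{LW} defined the distance between two points as the least local time collected by a path joining them. This gives a metric on the set of clusters. They extended L\'evy's theorem on reflected Brownian motion to this setting, and raised the question of the scaling limit.

In dimension two they conjectured that the limit is the conformally invariant metric on the loops of $\mathrm{CLE}_4$. That metric goes back to Werner and Wu \cite{WW} and to unpublished work of Sheffield, Watson and Wu. It was recently constructed by Kammerer, Kavvadias, Miller and Tian \cite{KKMT}, who showed that it is a function of the loops. As the loops are disjoint, each geodesic meets infinitely many of them.

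In dimensions $3,4,5$, Cai and Ding \cite{CD26} recently proved Werner's conjecture \cite{We} that the clusters have a scaling limit. This describes the sets on which the distance vanishes. To our knowledge, no limit for the distances themselves was known in any dimension $d\ge3$. We construct it here, and find that it is quite different from the planar metric.

\begin{theorem}[Informal version of Theorems \ref{thm:conv}--\ref{thm:mob}]
For $d\in\{3,4,5\}$, the Lupu--Werner metric on $\Z^d$ converges under rescaling to a M\"obius covariant metric on the continuum clusters. Any two clusters are joined by a unique geodesic, which visits finitely many clusters. The metric is not a function of the clusters.
\end{theorem}

\subsection{Limits of metrics on critical clusters}

Convergence of the clusters leaves two questions open. The first is the cost of passing directly from one large cluster to another. Such clusters touch along roughly $N^{(d-2)/2}$ edges at scale $N$ \cite{CD25a,CD25b}, and the cost is the smallest local time on these edges. One expects the cheap edges to form a Poisson process directed by a measure on the contact set, as in the work of Garban, Pete and Schramm on planar near-critical percolation \cite{GPS13,GPS18}. A route to pivotal measures through sharp arm asymptotics is proposed in \cite[Remark 1.5]{CD26}. We use instead the exploration martingale of \cite{LW,DW}, which is also behind the explicit law of the cluster capacity (see \cite{DPR22}). The idea of reading the mass of a local set from the change that it causes in the Green function comes from the planar theory \cite{ALS,APS}.

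The second question is specific to the metric. There are very many small clusters, and geodesics could run through them, as they do in the plane. To rule this out we grow balls from both ends of a geodesic and integrate over their radii. Two explorations stopped at a common point sampled from length measure were used by Miller and Sheffield \cite{MS}, and by \cite[Part III, Section 7]{KKMT} to prove that the $\mathrm{CLE}_4$ metric is determined by the loops. In our setting this device bounds the expected number of small clusters on a geodesic by an electrical conductance between the two balls. We can estimate that conductance because a bounded ball has the law of a cluster (Lemma \ref{lem:ball}).

\subsection{Setup}

Throughout, $d\in\{3,4,5\}$ and
\[\alpha=(d-2)/2.\]
Distances in $\R^d$ are taken in the supremum norm, $\Lambda(x,r)=x+(-r,r)^d$ and $\Lambda_r=\Lambda(0,r)$. Brownian motion has generator $\Delta$, and $G$ is its Green function.

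We give each edge of $N^{-1}\Z^d$ the conductance $N^{-2\alpha}$, so that its cable has length $N^{2\alpha}$. Let $\varphi$ be the GFF on this cable system. Its covariance $G_N$ converges to $G$ off the diagonal, and $G_N(x,y)\asymp(|x-y|\vee N^{-1})^{-2\alpha}$.

Let $L_e$ be the local time at zero of $\varphi$ on the edge $e$, normalized as an occupation density. We call $e$ \emph{open} if $L_e=0$ and \emph{closed} otherwise. Let $\delta_N(x,y)$ be the infimum of the local time along continuous paths from $x$ to $y$. For two vertices this is the infimum of $\sum L_e$ over lattice paths. In law, $\delta_N$ is $N^\alpha$ times the Lupu--Werner pseudo-metric of $\Z^d$ with unit conductances. We write $\BB_s(Z)=\{x:\delta_N(Z,x)\le s\}$.

The \emph{cluster} $\CC(z)$ of a vertex $z$ is the closure of its connected component in $\{\varphi\ne0\}$. For clusters and balls, diameter and inclusion in a box refer to the set of vertices. Let $\Gamma_N^{\eps,R}$ be the family of clusters contained in $\Lambda_R$ with diameter larger than $\eps$.

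Finite families of compact sets converge if they can be numbered so that each member converges in the Hausdorff distance. If they carry functions on pairs, we also ask that these converge in $[0,\infty]$. By \cite[Theorems 1.1 and 1.3]{CD26}, there is a random countable family $\Gamma$ of compact sets such that:
\begin{itemize}
\item $\Gamma_N^{\eps,R}$ converges in law to the corresponding subfamily $\Gamma^{\eps,R}$, for all $\eps,R>0$;
\item the law of $\Gamma$ is invariant under M\"obius transformations;
\item every member of $\Gamma$ has box dimension $d/2+1$, and hence zero Lebesgue measure.
\end{itemize}

\subsection{Main results}

Let $X$ be a Brownian motion and $H_K$ its hitting time of $K$. For compact sets $K,A$, a bounded continuous $f\ge0$ and $a,\theta>0$, put
\[
u(y)=E_y\big[f(X_{H_K})e^{-aH_K}\big],\qquad q(y)=E_y\big[G(X_{H_{K\cup A}},y)\big]-E_y\big[G(X_{H_K},y)\big],
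\]
where terms with an infinite hitting time are zero. Define
\begin{equation}\label{eq:Phi}
\Phi_{a,\theta}(K,A;f)=\int_{\R^d\setminus(K\cup A)}a\,u(y)\,\frac{1-e^{-\theta^2q(y)/2}}{\theta}\,dy .
\end{equation}

\begin{proposition}[Contact measures]\label{prop:contact}
There is a measurable map $\lambda$ from pairs of compact sets to finite measures such that, for all $f$ as above and all $\eps,R,\eta>0$,
\begin{equation}\label{eq:iter}
\lim_{a\to\infty}\limsup_{\theta\to0}\PP\Big[\max_{\CC\ne\CC'\in\Gamma^{\eps,R}}\Big|\Phi_{a,\theta}(\CC,\CC';f)-\int f\,d\lambda(\CC,\CC')\Big|>\eta\Big]=0 .
\end{equation}
Almost surely, for all distinct $\CC,\CC'\in\Gamma$, the measure $\lambda(\CC,\CC')$ equals $\lambda(\CC',\CC)$ and is carried by $\CC\cap\CC'$.
\end{proposition}

\begin{definition}\label{def:D}
Given $\Gamma$, attach to the unordered pairs $\{\CC,\CC'\}$ independent Poisson processes on $\R^d\times(0,\infty)$ with intensities $\lambda(\CC,\CC')(dx)\,dt$. For a positive function $g$, let $w^g(\CC,\CC')$ be the infimum of $g(x)t$ over the points $(x,t)$ attached to this pair. Set
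\[
D^g(\CC,\CC')=\inf\sum_{i=1}^n w^g(\CC_{i-1},\CC_i),
\]
where the infimum is over finite chains $\CC=\CC_0,\dots,\CC_n=\CC'$ of distinct members of $\Gamma$. For $g\equiv1$ we write $w$ and $D$. Thus $w(\CC,\CC')$ is exponential, with rate the total mass of $\lambda(\CC,\CC')$.
\end{definition}

\begin{theorem}[Convergence of the metric]\label{thm:conv}
For all $\eps,R>0$, the pair $(\Gamma_N^{\eps,R},\delta_N)$ converges in law to $(\Gamma^{\eps,R},D)$ as $N\to\infty$.
\end{theorem}

\begin{theorem}[Geodesics]\label{thm:geo}
Almost surely, $D$ is a metric on $\Gamma$ with finite values, and for each pair of clusters the infimum defining $D$ is attained by a unique finite chain. The sequence of clusters visited by the $\delta_N$-geodesic converges to this chain, jointly with the convergence in Theorem \ref{thm:conv}. Given $\Gamma$, the distance between two distinct clusters has a law without atoms. In particular, $D$ is not a function of $\Gamma$.
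\end{theorem}

Thus the number of edges on which a macroscopic geodesic meets a zero of the field is tight, and converges in law.

\begin{theorem}[M\"obius covariance]\label{thm:mob}
Let $\psi$ be a M\"obius transformation with conformal factor $|\psi'|$. Almost surely, $\lambda(\psi\CC,\psi\CC')=\psi_*\big(|\psi'|^\alpha\lambda(\CC,\CC')\big)$ for all distinct $\CC,\CC'\in\Gamma$. Consequently, for $g=|\psi'|^{-\alpha}$, the image of $(\Gamma,D^g)$ under $\psi$ has the law of $(\Gamma,D)$.
\end{theorem}

\subsection{Outline}

Section \ref{sec:prelim} states the results on critical clusters that we use, several of which are recent preprints, and proves a tail bound for excursions that hit a cluster. Section \ref{sec:reduction} reduces Theorems \ref{thm:conv} and \ref{thm:geo} to two propositions. Section \ref{sec:balls} compares balls with clusters and confines geodesics to a bounded region. Section \ref{sec:small} shows that geodesics avoid small clusters. Section \ref{sec:contact} constructs the contact measures, and Section \ref{sec:mob} proves their covariance.

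\section{Preliminaries}\label{sec:prelim}

Constants $C,c$ may depend on $d$ and on the parameters fixed in a given statement. They never depend on $N$, on a vertex or on an obstacle. They do not depend on the parameters $\eps',a,\theta$ unless this is indicated.

\subsection{Critical clusters}

By \cite{CD24} (see also \cite{DPR24} for $d=3$), for $1/N\le r\le\rho$,
\begin{equation}\label{eq:arm}
\PP[\text{some cluster meets both }\Lambda(x,r)\text{ and }\Lambda(x,\rho)^c]\le C(r/\rho)^\alpha .
\end{equation}
In particular $\PP[\diam\CC(z)>\rho]\le C(N\rho)^{-\alpha}$. By \cite{Lu}, the signs of the clusters are independent and uniform given $|\varphi|$, and
\begin{equation}\label{eq:2pt}
\PP[y\in\CC(z)]\le CN^{-2\alpha}G_N(y,z).
\end{equation}
The two-arm estimate of \cite[Theorem 1.1]{CD25a} gives, for $z_1,z_2\in\Lambda_R$, $\rho\ge CR$ and large $N$,
\begin{equation}\label{eq:2arm}
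\PP[\CC(z_1)\ne\CC(z_2),\ \CC(z_1)\not\subset\Lambda_\rho,\ \CC(z_2)\not\subset\Lambda_\rho]\le C(N\rho)^{-2\alpha}(R/\rho)^{3-d/2}.
\end{equation}
We also need that long clusters are thick.

\begin{theorem}[{\cite[Theorem 1.1]{DPR26}}]\label{thm:thick}
For all $t,p>0$ there is $v>0$ such that the following holds with probability at least $1-p$, for each vertex $x$ and each $r\ge1/(vN)$. Every connected component of the open edges inside $\Lambda(x,r)$ with diameter at least $tr$ has capacity at least $vr^{2\alpha}$ and at least $v(Nr)^{d-\alpha}$ vertices.
\end{theorem}

This lets us pass from clusters of given vertices to all large clusters.

\begin{lemma}\label{lem:root}
Fix $\eps,R,\eta>0$ and $k\in\{1,2\}$. Let $\mathcal P$ be any property of $k$-tuples of distinct members of $\Gamma_N^{\eps,R}$, possibly depending on the whole field. For large $N$,
\[
\PP[\text{some tuple has }\mathcal P]\le\eta+CN^{k(\alpha-d)}\sum_{z_1,\dots,z_k\in\Lambda_R}\PP[(\CC(z_1),\dots,\CC(z_k))\text{ has }\mathcal P].
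\]
\end{lemma}

\begin{proof}
By Theorem \ref{thm:thick}, outside an event of probability $\eta$ each tuple is counted at least $cN^{k(d-\alpha)}$ times.
\end{proof}

\subsection{Obstacles and excursions}

An \emph{obstacle} is a compact subset $K$ of the cable system, each component of which contains a vertex. If a vertex $y\notin K$ is adjacent to a vertex of $K$, we call the part of that edge outside $K$ a \emph{gap} at $y$. Let $k_K(y)$ be the sum of the reciprocal lengths of the gaps at $y$. If $k_K(y)>0$, then $k_K(y)\ge N^{-2\alpha}$, and $k_K(y)$ is at least a fraction $1/(2d)$ of the total conductance at $y$.

Let $\PP_K$ be the law of the GFF that vanishes on $K$, and $G_K$ its covariance. We write $\En$ for the Dirichlet form. Suppose that $K$ is a union of clusters or bounded balls around given vertices. Then the field vanishes on $\partial K$. By the strong Markov property \cite{Lu}, given the field on $K$, the rest has law $\PP_K$. By the loop soup representation, clusters under $\PP_K$ are stochastically smaller than under $\PP$. Hence \eqref{eq:arm} and \eqref{eq:2pt} also hold under $\PP_K$.

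In the discrete setting, $X$ denotes the diffusion on the cable system. Its clock runs only at vertices, in such a way that its trace on them is the random walk with jump rate $N^2$ along each edge. We say that $X$ \emph{ends at} $y$ if it hits $K$ and $y$ is the last vertex visited before that. From a vertex $x$ this has probability $G_K(x,y)k_K(y)$. Define
\[
\nn_K=\sum_{y\notin K}k_K(y)P_y,\qquad \omega_z(S)=\sum_{x\sim z,\ x\notin K}P_x[X\text{ ends in }S],
\]
where paths are stopped at $K$. The measure $\omega_z$ has mass at most $2d$.

The \emph{span} of a path is the largest distance from its starting point to a vertex that it visits. An \emph{$r$-cell} is the set of vertices in a half-open cube of the grid $(r/4)\Z^d$.

\begin{lemma}\label{lem:span}
Let $r\ge1/N$, let $B$ be an $r$-cell and let $0\le a\le N^2$. If $T_r$ is the time at which the span reaches $r$, then
\[
\nn_K[e^{-aT_r};\ X_0\in B,\ \mathrm{span}\ge r]\le Cr^{2\alpha}e^{-cr\sqrt a}.
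\]
\end{lemma}

\begin{proof}
Let $U$ be the set of vertices at distance at least $r/2$ from $B$. By reversibility, the mass of paths that start in $B$ and reach $U$ equals the mass of excursions from $U\setminus K$ that end in $B$. This is at most the effective conductance between $U$ and $B$ in the whole lattice, which is at most $Cr^{2\alpha}$. This suffices if $r\le8/N$. Otherwise the walk must still travel $r/8$ after reaching $U$. The Laplace transform of the time that this takes is at most $Ce^{-cr\sqrt a}$.
\end{proof}

\subsection{The local time on an edge}

Given the values at the vertices, the restrictions of $\varphi$ to the edges are independent Brownian bridges. Let $e=(x,y)$ be a directed edge. On $\{L_e>l\}$, let $\varrho_e(l)$ be the cable length between $y$ and the point where the local time counted from $x$ first exceeds $l$.

\begin{lemma}\label{lem:edge}
Condition on the values at the vertices.
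\begin{enumerate}
\item[(i)] The density of $L_e$ at $l>0$ is $\EE[Z_e(l)\one_{L_e>l}]$, for either of the two choices
\[
Z_e(l)=|\varphi_y|/\varrho_e(l)\qquad\text{and}\qquad Z_e(l)=N^{-2\alpha}(|\varphi_x|+|\varphi_y|+l).
\]
\item[(ii)] Given also that $e$ is closed and that $\varrho_e(0)=\varrho$, the probability that $L_e>l$ is $\exp(-(l|\varphi_y|+l^2/2)/\varrho)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $b=N^{2\alpha}$, let $p_t$ be the centered Gaussian density of variance $t$, and put $h_v(t)=vp_t(v)/t$. By L\'evy's theorem, the time at which a Brownian motion started from $\varphi_x$ reaches local time $l$ has density $h_v$, where $v=|\varphi_x|+l$. Hence
\[
\PP[L_e>l,\ b-\varrho_e(l)\in dt]=h_v(t)\,p_{b-t}(\varphi_y)\,dt/p_b(\varphi_x-\varphi_y).
\]
Integrating gives $\PP[L_e>l]=p_b(v+|\varphi_y|)/p_b(\varphi_x-\varphi_y)$. So the density of $L_e$ is $h_{v+|\varphi_y|}(b)/p_b(\varphi_x-\varphi_y)$, which is the second formula in (i). The first follows from $h_v*h_{|\varphi_y|}=h_{v+|\varphi_y|}$. For (ii), apply the formula for $\PP[L_e>l]$ to the bridge that remains after the first zero.
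\end{proof}

\subsection{The exploration martingale}\label{sec:mart}

Fix an obstacle $K$ and a vertex $z\notin K$, and work under $\PP_K$. Let $A=\CC(z)$, and let $A_t$ be the set of points joined to $z$ inside $A$ by a path of cable length at most $t$. For a signed measure $\mu$ on the vertices with exponential decay, set
\[
M_t(\mu)=\EE_K[(\varphi,\mu)\mid\varphi|_{A_t}],\qquad Q_t(\mu)=G_K(\mu,\mu)-G_{K\cup A_t}(\mu,\mu).
\]
As in \cite{LW,DW}, the Markov property shows that the $M_t(\mu)$ are continuous martingales with $d\langle M(\mu),M(\mu')\rangle_t=-dG_{K\cup A_t}(\mu,\mu')$. The variable $M_0(\mu)$ is centered Gaussian with variance $Q_0(\mu)=(G_K\mu(z))^2/G_K(z,z)$, and $M_\infty(\mu)=\sum_{y\in A}\mu(y)\varphi_y$. For a set $S$ of vertices, write
\begin{equation}\label{eq:QS}
Q(S)=Q_\infty(k_K\one_S)=\nn_K[X\text{ starts in }S,\text{ hits }A,\text{ and ends in }S].
\end{equation}

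\begin{lemma}\label{lem:mart}
The following hold under $\PP_K$.
\begin{enumerate}
\item[(i)] If $\mu\ge0$ and $\theta>0$, then $W_t=\exp(-\theta|M_t|-\theta^2Q_t/2)$ is a martingale and $\EE_K[1-W_t]\le\theta\sqrt{Q_0}$.
\item[(ii)] For any $\mu$ and $\eta\le1$, we have $\PP_K[|M_\infty|>\eta]\le C\eta^{-2}\EE_K[1\wedge Q_\infty]$.
\item[(iii)] If $z\notin S$ or $k_K(z)=0$, then for all $x>0$,
\[
\PP_K[Q(S)>x]\le CN^{-\alpha}\omega_z(S)x^{-1/2},\qquad \EE_K[Q(S)\wedge x]\le CN^{-\alpha}\omega_z(S)x^{1/2}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For real $\theta$, the process $\exp(\theta M_t-\theta^2Q_t/2)$ is the conditional expectation of $\exp(\theta(\varphi,\mu)-\theta^2G_K(\mu,\mu)/2)$. If $\mu\ge0$, then $M_t$ keeps the sign of $\varphi_z$, so $W$ is a martingale. Moreover $\EE_K[1-W_0]=\PP[|\xi|\le\theta\sqrt{Q_0}]$ for a standard Gaussian $\xi$. This proves (i).

Taking $\theta=\pm1/\eta$ gives
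\[
\EE_K\big[(\cosh(M_\infty/\eta)-1)e^{-Q_\infty/(2\eta^2)}\big]=\EE_K\big[1-e^{-Q_\infty/(2\eta^2)}\big].
\]
Then (ii) follows by treating separately the cases $Q_\infty\le\eta^2$ and $Q_\infty>\eta^2$.

For (iii), let $\mu=k_K\one_S$. Since $\mu(z)=0$, a last exit decomposition gives $G_K\mu(z)\le G_K(z,z)N^{-2\alpha}\omega_z(S)$. As $G_K(z,z)\le CN^{2\alpha}$, we get $\sqrt{Q_0}\le CN^{-\alpha}\omega_z(S)$. Apply (i) with $\theta=x^{-1/2}$ to get the first bound, and integrate to get the second.
\end{proof}

The bound in (iii) is additive in $S$. We will sum it over the cells of a given scale, with no loss from their number.

\section{Convergence of the metric: main ingredients}\label{sec:reduction}

Let $w_N(\CC,\CC')$ be the least value of $L_e$ among the edges joining $\CC$ to $\CC'$, or $\infty$ if there is no such edge. The following two propositions are proved in Sections \ref{sec:contact} and \ref{sec:small}, respectively.

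\begin{proposition}\label{prop:w}
For all $\eps,R>0$, the pair $(\Gamma_N^{\eps,R},w_N)$ converges in law to $(\Gamma^{\eps,R},w)$.
\end{proposition}

\begin{proposition}\label{prop:geo}
For all $\eps,R,\eta>0$ there are $T,\eps',R''>0$ such that, for large $N$, the following holds with probability at least $1-\eta$. Any two members of $\Gamma_N^{\eps,R}$ are joined by a $\delta_N$-geodesic of length at most $2T$ that visits only clusters of $\Gamma_N^{\eps',R''}$.
\end{proposition}

Given the vertex values and the set of closed edges, the positive $L_e$ are independent and have no atoms. So a.s.\ all geodesics between two given clusters cross the same sequence of closed edges.

\begin{proof}[Proof of Theorems \ref{thm:conv} and \ref{thm:geo} assuming Propositions \ref{prop:contact}, \ref{prop:w} and \ref{prop:geo}]
\step{1}{Convergence}
Call $F=(\eps,R)$ a level. A level is finer if $\eps$ is smaller and $R$ is larger. Let $\delta_N^F$ be the least $w_N$-weight of a chain in $\Gamma_N^F$, and define $D^F$ from $w$ in the same way. Both decrease as $F$ gets finer. Also $\delta_N\le\delta_N^F$ and $D^F\downarrow D$.

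Since $\Gamma$ is countable and scale invariant, a.s.\ no cluster has diameter exactly $\eps$ or touches $\partial\Lambda_R$ only from inside. So passing from a finer family to $\Gamma^F$ is a.s.\ continuous. By Proposition \ref{prop:w}, for any finer levels $F',F''$,
\begin{equation}\label{eq:levels}
(\Gamma_N^F,\delta_N^{F'},\delta_N^{F''})\to(\Gamma^F,D^{F'},D^{F''})\quad\text{in law}.
\end{equation}
Fix $\eta>0$. By Proposition \ref{prop:geo}, for every sufficiently fine $F'$ and large $N$, we have $\delta_N=\delta_N^{F'}\le2T$ on $\Gamma_N^F$ with probability at least $1-\eta$. Together with \eqref{eq:levels} and $D^{F'}\downarrow D$, this proves Theorem \ref{thm:conv}.

\step{2}{Geodesics}
Let $F''$ be finer than $F'$. The event that $D^{F''}\ne D^{F'}$ or $D^{F'}>2T$ somewhere on $\Gamma^F$ is open, so it has probability at most $\eta$ by \eqref{eq:levels}. Refining $F''$, we get $D=D^{F'}\le2T$ on $\Gamma^F$ with probability at least $1-\eta$. Hence a.s.\ all distances are finite and attained. They are positive because $w>0$.

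Given $\Gamma$ there are countably many chains, and the finite weights are independent exponential variables. So the minimizing chain is unique, and its length has no atoms. Finally, in a finite weighted graph, a unique minimizing chain remains minimizing under small changes of the weights. This gives the convergence of geodesics.
\end{proof}

\section{Metric balls}\label{sec:balls}

In this section we show that bounded balls are distributed as clusters, and deduce that geodesics do not travel far.

\subsection{Balls and clusters}

We use the following consequence of the L\'evy theorem of Lupu and Werner \cite[Proposition 1]{LW}. Consider the GFF on a finite cable system with the single boundary condition $\varphi_o=v\ge0$. Then $\BB_s(o)$ has the same law as the connected component of $o$ in $\{\varphi\ge-s\}$.

\begin{lemma}\label{lem:ball}
Let $K$ be an obstacle and $s\ge0$.
\begin{enumerate}
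\item[(i)] For every vertex $z\notin K$ and every measurable $F\ge0$,
\[
\EE_K[F(\BB_s(z));\ \BB_s(z)\text{ is bounded and disjoint from }K]=\EE_K[F(\CC(z));\ |\varphi_z|>s].
\]
\item[(ii)] If $K\neq\emptyset$, then $\PP_K[\BB_s(K)\text{ is bounded}]=\exp(-s^2\capa(K)/2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $s>0$.
\step{1}{Finite networks}
Take a finite network with two marked vertices $o,o'$, at effective resistance $\mathsf R$ from each other. Let $\PP^{v}$ be the law of the GFF with $\varphi_o=v\ge0$, and $\PP^{v,m}$ its law when also $\varphi_{o'}=m$. Let $S\ni o$ be a stopping set on whose boundary the field equals $m$. Under $\PP^v$, given the field on $S$ and on the event $o'\notin S$, the value $\varphi_{o'}$ is Gaussian with mean $m$. Its variance is the resistance $\mathsf R(S)$ between $S$ and $o'$. By Bayes' formula,
\[
p_{\mathsf R}(v-m)\,\EE^{v,m}[F(S);o'\notin S]=\EE^v[F(S)\,p_{\mathsf R(S)}(0);o'\notin S].
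\]
Apply this first with $S=\BB_s(o)$ and $m=0$. Then apply it with $S$ the component of $o$ in $\{\varphi\ge-s\}$ and $m=-s$. The two right-hand sides agree, by the result just quoted. In the second case $o'\notin S$ holds $\PP^{v,-s}$-a.s., and adding $s$ to the field turns $S$ into the cluster of $o$. Thus
\begin{equation}\label{eq:finite}
p_{\mathsf R}(v)\,\EE^{v,0}[F(\BB_s(o));o'\notin\BB_s(o)]=p_{\mathsf R}(v+s)\,\EE^{v+s,0}[F(\CC(o))].
\end{equation}

\step{2}{The whole lattice}
By monotone convergence we may assume that $F$ vanishes on sets that leave a fixed box. For (i), take $o=z$, and glue $K$ and the vertices outside $\Lambda_M$ into $o'$. Multiply \eqref{eq:finite} by $2$ and integrate over $v>0$. As $M\to\infty$ the field in the fixed box converges in total variation, and we get (i).

For (ii), glue $K$ into $o$, glue the vertices outside $\Lambda_M$ into $o'$, and take $v=0$. In the limit we get $e^{-s^2\capa(K)/2}$ times the probability that the cluster of $K$ is bounded for the field $\varphi+sh$. Here $\varphi$ has law $\PP_K$ and $h$ is the hitting probability of $K$. By the Cameron--Martin theorem, this field has a law equivalent to that of $\varphi$ plus a compactly supported function. So that probability is one.
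\end{proof}

Condition on $\BB_t(z_2)$, apply (i) to $\BB_s(z_1)$, and then apply (i) to $\BB_t(z_2)$. This gives
\begin{equation}\label{eq:twoballs}
\EE[F(\BB_s(z_1),\BB_t(z_2));\text{ bounded and disjoint}]\le\EE[F(\CC(z_1),\CC(z_2));\ \CC(z_1)\ne\CC(z_2)].
\end{equation}

\subsection{Geodesics stay in a bounded region}

Let $\tau_\rho(z)$ be the $\delta_N$-distance from $z$ to the vertices outside $\Lambda_\rho$, and let $\tau_\infty(z)=\lim_{\rho\to\infty}\tau_\rho(z)$. These quantities are constant on clusters. The ball $\BB_s(z)$ is bounded exactly when $s<\tau_\infty(z)$. By Lemma \ref{lem:ball}(ii), infinity is at finite distance, so a long detour could a priori be worthwhile.

\begin{lemma}\label{lem:bounded}
For all $\eps,R,\eta>0$ there are $T,R'$ such that, for large $N$, with probability at least $1-\eta$ all distinct $\CC,\CC'\in\Gamma_N^{\eps,R}$ satisfy
\begin{equation}\label{eq:bounded}
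\delta_N(\CC,\CC')<\tau_{R'}(\CC)+\tau_{R'}(\CC')\le2T .
\end{equation}
\end{lemma}

When \eqref{eq:bounded} holds, a geodesic from $\CC$ to $\CC'$ exists, and every such geodesic stays in $\Lambda_{R'}$.

\begin{proof}
We choose $T$ large, then $\beta$ small, then $\rho$ large, and then $R'$ large. We discard four bad events. By Lemma \ref{lem:root} it suffices to make their probabilities an arbitrarily small multiple of $N^{-\alpha}$ for one root, or of $N^{-2\alpha}$ for two roots.

\step{1}{The distance to infinity is bounded}
Given $\CC(z)$, the event $\tau_\infty(z)>T$ has probability $\exp(-T^2\capa(\CC(z))/2)$. By Theorem \ref{thm:thick} and \eqref{eq:arm}, we may therefore assume that $\tau_\infty\le T$ on $\Gamma_N^{\eps,R}$.

\step{2}{Balls spend time at scale $\rho$}
Put $h=2\beta\rho^{-\alpha}\le T$. Suppose that $0<\tau_\rho\le T$ and $\tau_\infty-\tau_\rho\le h$. Then for some integer $0\le j<T/h$ we have $jh<\tau_\rho$ and $\tau_\infty\le(j+2)h$. By both parts of Lemma \ref{lem:ball}, for each $j$ this has probability at most
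\[
2h^2\,\EE[\capa(\BB_{jh}(z));\ jh<\tau_\rho]\le2h^2\,\EE[\capa(\CC(z))\wedge C\rho^{2\alpha}]\le Ch^2N^{-\alpha}\rho^\alpha .
\]
Here we used $\PP[\capa(\CC(z))>x]\le CN^{-\alpha}x^{-1/2}$, which follows from \eqref{eq:arm}. The sum over $j$ is at most $CT\beta N^{-\alpha}$. Next, Lemma \ref{lem:ball}(i) and \eqref{eq:arm} give
\[
\EE[(\tau_\infty\wedge T-\tau_{R'})_+]=\int_0^T\PP[\tau_{R'}\le s<\tau_\infty]\,ds\le CT(NR')^{-\alpha}.
\]
Using Markov's inequality, we may thus assume that $\tau_\infty-\tau_\rho>h$ and $\tau_\infty-\tau_{R'}\le h/2$ on $\Gamma_N^{\eps,R}$. Then $\tau_{R'}-\tau_\rho\ge\beta\rho^{-\alpha}$.

\step{3}{The two balls meet}
Consider the set of $(s,t)\in[0,T]^2$ for which $\BB_s(z_1)$ and $\BB_t(z_2)$ are bounded, disjoint, and both leave $\Lambda_\rho$. By \eqref{eq:twoballs} and \eqref{eq:2arm}, its expected area is at most $CT^2(N\rho)^{-2\alpha}\rho^{d/2-3}$. If the first inequality in \eqref{eq:bounded} fails, this set contains $\prod_{i=1,2}[\tau_\rho(z_i),\tau_{R'}(z_i))$, whose area is at least $\beta^2\rho^{-2\alpha}$. This has probability at most $CT^2\beta^{-2}\rho^{d/2-3}N^{-2\alpha}$. Since $d<6$, taking $\rho$ large completes the proof.
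\end{proof}

\section{Geodesics avoid small clusters}\label{sec:small}

In this section we prove Proposition \ref{prop:geo}. Fix $\eps,R$, take $T,R'$ from Lemma \ref{lem:bounded}, and let $\eps'<1/4$.

\subsection{Short excursions between a cluster and an obstacle}

For disjoint obstacles $K$ and $A$, let $b(K,A)$ be the $\nn_K$-mass of the paths that start in $\Lambda_{R'}\setminus A$, hit $A$, and have span in $[1/N,2\eps']$ up to that time. Let $n(K,A)$ be the number of vertices outside $K\cup A$ that are adjacent to both $K$ and $A$.

\begin{lemma}\label{lem:short}
For every obstacle $K$ and every vertex $z\notin K$,
\[
\EE_K[b(K,\CC(z));\ \diam\CC(z)>\eps]\le CN^{-\alpha}(\eps')^\alpha\log(1/\eps'),\qquad \EE_K[n(K,\CC(z))]\le C .
\]
\end{lemma}

\begin{proof}
Write $A=\CC(z)$.
\step{1}{One cell}
Let $r=2^i/N\le2\eps'$ with $i\ge0$, and let $B$ be an $r$-cell. Let $b_B$ be the contribution to $b(K,A)$ of the paths that start in $B$ and have span in $[r,2r)$. Let $\Lambda'\subset\Lambda$ be the boxes of radii $4r$ and $8r$ around a vertex of $B$. We claim that
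\begin{equation}\label{eq:cell}
b_B\le Cr^\alpha\big(r^\alpha\wedge Q(\Lambda)^{1/2}\big).
\end{equation}
Let $A'$ be the part of $A$ that lies in $\overline{\Lambda'}$ and not inside a gap of $K$. Kill the diffusion on $K$ and on the vertices outside $\Lambda$. Let $p$ be the probability of hitting $A'$, let $g$ be the potential of $k_K\one_\Lambda$, and set
\[
J=\sum_yk_K(y)p(y)=\En(g,p).
\]
Then $b_B\le J$, and $b_B\le Cr^{2\alpha}$ by Lemma \ref{lem:span}.

The energy $\En(p,p)$ is the total current leaving $A'$. The current into $K$ is $J$. The remaining current is at most the conductance between $\overline{\Lambda'}$ and $\Lambda^c$. So $\En(p,p)\le J+Cr^{2\alpha}$. Let $g'$ be the orthogonal projection of $g$ on the functions that are harmonic off $A'$. Then $\En(g',g')$ is the $\nn_K$-mass of the paths that stay in $\Lambda$, hit $A'$ and then hit $K$. By \eqref{eq:QS} it is at most $Q(\Lambda)$. Since $J=\En(g',p)$, the Cauchy--Schwarz inequality gives
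\[
J^2\le Q(\Lambda)(J+Cr^{2\alpha}).
\]
Hence $J\wedge r^{2\alpha}\le Cr^\alpha Q(\Lambda)^{1/2}$, which proves \eqref{eq:cell}.

\step{2}{Summing over cells and scales}
Recall that $\PP_K[\diam A>\eps]\le CN^{-\alpha}$. If $z\notin\Lambda$, Lemma \ref{lem:mart}(iii) gives
\[
\EE_K[r^\alpha\wedge Q(\Lambda)^{1/2};\ \diam A>\eps]\le CN^{-\alpha}\Big(r^d+\omega_z(\Lambda)\int_{r^d}^{r^\alpha}\frac{dx}x\Big).
\]
At most $Cr^{-d}$ cells meet $\Lambda_{R'}$, and the boxes $\Lambda$ have bounded overlap. For the boundedly many cells with $z\in\Lambda$ we use $b_B\le Cr^{2\alpha}$. So the scale $r$ contributes at most $CN^{-\alpha}r^\alpha\log(1/r)$. Summing over $r$ gives the first bound.

\step{3}{Common neighbors}
Let $y$ be counted by $n(K,A)$, let $x\in A$ be adjacent to it, and let $S_y$ consist of $y$ and its neighbors. If $k_K(x)>0$, consider the paths that go from $x$ directly to $K$. Otherwise consider those that visit $y,x,y$ and then go to $K$. In both cases \eqref{eq:QS} gives $Q(S_y)\ge(2d)^{-3}N^{-2\alpha}$. If $z\notin S_y$, this has probability at most $C\omega_z(S_y)$ by Lemma \ref{lem:mart}(iii). Summing over $y$ gives the second bound.
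\end{proof}

\subsection{Counting the small clusters on a geodesic}

\begin{proof}[Proof of Proposition \ref{prop:geo}]
\step{1}{Reduction}
Fix $z_1,z_2\in\Lambda_R$ and directed edges $e=(x,y)$, $e'=(x',y')$ in $\Lambda_{R'}$. Let $H(e,e')$ be the event that all of the following hold:
\begin{itemize}
\item $\CC(z_1)$ and $\CC(z_2)$ are distinct members of $\Gamma_N^{\eps,R}$ that satisfy \eqref{eq:bounded};
\item all geodesics from $z_1$ to $z_2$ cross the same sequence of closed edges, in which $(x,y)$ is immediately followed by $(y',x')$;
\item the cluster $\CC(y)=\CC(y')$ has diameter at most $\eps'$;
\item $\delta_N(z_1,y)<\tau_{R'}(z_1)$.
\end{itemize}
This event depends only on the local times of the edges. By \eqref{eq:bounded}, every vertex $y$ of the geodesic satisfies $\delta_N(z_i,y)<\tau_{R'}(z_i)$ for at least one $i$. By symmetry, the last condition therefore costs only a factor $2$. We will show that, uniformly in $z_1,z_2$,
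\begin{equation}\label{eq:goal}
\limsup_{N\to\infty}N^{2\alpha}\,\PP\Big[\bigcup_{e,e'}H(e,e')\Big]\le C(\eps')^\alpha\log(1/\eps').
\end{equation}
By Lemmas \ref{lem:root} and \ref{lem:bounded}, for small $\eps'$ the geodesics then stay in $\Lambda_{R'}$ and avoid clusters of diameter at most $\eps'$, with high probability. By \eqref{eq:arm}, for large $R''$ the clusters that meet $\Lambda_{R'}$ lie in $\Lambda_{R''}$ with high probability. So \eqref{eq:goal} implies the proposition.

\step{2}{Cutting the geodesic}
Let $H^{l,l'}$ be the event that $H(e,e')$ holds after $L_e,L_{e'}$ are replaced by $l,l'>0$. Condition on the vertex values and on the field off $e$ and $e'$. By Lemma \ref{lem:edge}(i),
\begin{equation}\label{eq:cut}
\PP[H(e,e')]=\EE\int_0^\infty\!\!\int_0^\infty Z_e(l)Z_{e'}(l')\,\one\{H^{l,l'},\ L_e>l,\ L_{e'}>l'\}\,dl\,dl' .
\end{equation}
Put $s=\delta_N(z_1,x)+l$, $t=\delta_N(z_2,x')+l'$ and $A=\BB_s(z_1)$. Let $K\subset\BB_t(z_2)$ be the set of points reached from $z_2$ by a path that collects local time at most $t$, all of it on edges with both endpoints in $\Lambda_{R'}$. This is a bounded stopping set, and the field vanishes on its boundary.

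Suppose that the indicator in \eqref{eq:cut} equals one. The actual weights are obtained from the modified ones by raising $l,l'$ to $L_e,L_{e'}$. The parts of the modified geodesic from $z_1$ to $x$ and from $z_2$ to $x'$ avoid $e$ and $e'$, so they are still geodesics. They lie in $\Lambda_{R'}$. The modified geodesic has length $s+t\le2T$, and its sequence of closed edges is unique. For the actual weights it follows that:
\begin{itemize}
\item $A$ is bounded and contains $\CC(z_1)$, and $K$ contains $\CC(z_2)$;
\item the sets $A$, $K$ and $\CC(y)$ are pairwise disjoint;
\item the gap of $A$ on $e$ has length $\varrho_e(l)$, and the gap of $K$ on $e'$ has length $\varrho_{e'}(l')$.
\end{itemize}
We now use $(s,t)$ as the variables of integration. For fixed $(s,t)$, let $E_{s,t}$ be the event that $A$ is bounded, $A\cap K=\emptyset$, $\diam A>\eps$ and $\diam\CC(z_2)>\eps$. Condition on $K$, and apply Lemma \ref{lem:ball}(i) and \eqref{eq:arm}. For any $F\ge0$ we get
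\begin{equation}\label{eq:toclusters}
\EE[F(K,A);E_{s,t}]\le CN^{-\alpha}\sup_{K\not\ni z_1}\EE_K[F(K,\CC(z_1));\ \diam\CC(z_1)>\eps].
\end{equation}

\step{3}{The case $y\ne y'$}
Use $Z_e(l)=|\varphi_y|/\varrho_e(l)$, and the same choice for $e'$. The sum of \eqref{eq:cut} over the pairs with $y\ne y'$ is at most
\[
\int_{[0,2T]^2}\EE\Big[\one_{E_{s,t}}\sum_{y\ne y'}k_A(y)k_K(y')\,|\varphi_y\varphi_{y'}|\,\one\{y\in\CC(y'),\ \diam\CC(y')\le\eps'\}\Big]ds\,dt,
\]
where $y,y'\in\Lambda_{R'}\setminus(A\cup K)$. Condition on the field on $A\cup K$. For a given $y'$, let $U$ be the outer vertex boundary of $\Lambda(y',2\eps')$, and reveal also the clusters that meet $U$. The summand vanishes if $y$ or $y'$ is revealed. Otherwise we use that signs are independent, so that $\EE[|\varphi_y\varphi_{y'}|;y\in\CC(y')]=\EE[\varphi_y\varphi_{y'}]$ for the remaining field. This is at most $G_{A\cup K\cup U}(y',y)$.

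Now $k_A(y)G_{A\cup K\cup U}(y',y)$ is the probability that $X$, started from $y'$, enters $A$ through a gap at $y$ before hitting $K\cup U$. So the conditional expectation of the inner sum is at most $b(K,A)$. By \eqref{eq:toclusters} and Lemma \ref{lem:short}, these pairs contribute at most $CN^{-2\alpha}(\eps')^\alpha\log(1/\eps')$.

\step{4}{The case $y=y'$}
Outside an event of probability $o(N^{-2\alpha})$, we have $|\varphi|\le N^\alpha\log N$ at all vertices of $\Lambda_{R'}$. We may insert this condition on both sides of \eqref{eq:cut}. The second choice in Lemma \ref{lem:edge}(i) then gives $Z_e(l)Z_{e'}(l')\le CN^{-2\alpha}\log^2N$. For fixed $(s,t)$, at most $Cn(K,A)$ pairs $(e,e')$ contribute. By \eqref{eq:toclusters} and Lemma \ref{lem:short}, their total contribution is at most $CN^{-3\alpha}\log^2N$. This proves \eqref{eq:goal}.
\end{proof}

\section{Contact measures}\label{sec:contact}

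In this section we prove Propositions \ref{prop:contact} and \ref{prop:w}. For distinct clusters $K$ and $A$, put
\[
\lambda_N(K,A;f)=\sum_{y\in A}f(y)k_K(y)|\varphi_y|,\qquad \beta_N(K,A)=\sum_{y\in A}k_K(y).
\]
By Lemma \ref{lem:edge}(ii), these sums govern the law of $w_N(K,A)$. We will show that $\beta_N$ is negligible and that $\lambda_N$ is close to a discrete version of \eqref{eq:Phi}.

For use in Section \ref{sec:mob} we include a weight. Fix a continuous function $\sigma$ on $\R^d$, bounded away from $0$ and $\infty$. Put $\theta_y=\theta\sigma(y)^{-\alpha}$, and define
\begin{align*}
u(y)&=E_y\Big[f(X_{H_K})\exp\Big(-a\int_0^{H_K}\sigma(X_t)^2dt\Big)\Big],\\
\Phi^\sigma_{a,\theta}(K,A;f)&=\int_{\R^d\setminus(K\cup A)}a\,\sigma(y)^2u(y)\,\frac{1-e^{-\theta_y^2q(y)/2}}{\theta_y}\,dy .
\end{align*}
Let $u_N$ be the analogue of $u$ for the cable diffusion, with $f$ evaluated at the vertex where $X$ ends. Put $\mu(y)=aN^{-d}\sigma(y)^2u_N(y)$ and $q_N(y)=G_K(y,y)-G_{K\cup A}(y,y)$, and set
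\[
\Phi_N(K,A;f)=\sum_{y\notin K\cup A}\mu(y)\,\frac{1-e^{-\theta_y^2q_N(y)/2}}{\theta_y}.
\]
For fixed $a$, the function $u_N$ decays exponentially in the distance to $K$, uniformly in large $N$.

\subsection{Clusters are easy to hit}

Let $\pi_N(\zeta)$ be the largest probability that the walk travels distance $\sqrt\zeta$ before hitting $\CC$. The maximum is over $\CC\in\Gamma_N^{\eps,R}$ and over starting vertices within distance $\zeta$ of $\CC$. The next proof follows the usual scheme of near-independence across scales and a union bound (compare \cite{GM}).

\begin{lemma}\label{lem:hit}
For every $\eta>0$, we have $\lim_{\zeta\to0}\limsup_{N\to\infty}\PP[\pi_N(\zeta)>\eta]=0$.
\end{lemma}

\begin{proof}
\step{1}{Good scales}
Fix a vertex $x$. Consider the scales $r=16^{-i}$ in $[8\zeta,\sqrt\zeta/16]$. Their number $n$ is at least $c\log(1/\zeta)$. For each $r$, choose an $r/8$-net of $\partial\Lambda(x,r)$ with a bounded number of points. Call $r$ \emph{good} if, in the box of radius $r/4$ around each net point, every open component of diameter at least $r/10$ has capacity at least $vr^{2\alpha}$. By Theorem \ref{thm:thick}, for any $p>0$ we can choose $v$ so that each scale is good with probability at least $1-p$ for large $N$. This event depends only on the field in $\Lambda(x,2r)\setminus\Lambda(x,r/2)$.

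\step{2}{Decoupling}
Let $\mu_r$ be signed measures on these annuli. Let $\chi_r$ be a $C/r$-Lipschitz cutoff that equals $1$ on the annulus and vanishes off $\Lambda(x,4r)\setminus\Lambda(x,r/4)$. Hardy's inequality on $\Z^d$ gives $\sum_r\En(\chi_rg,\chi_rg)\le C_0\En(g,g)$ for finitely supported $g$. Hence
\[
\Big(\sum_r(\mu_r,g)\Big)^2=\Big(\sum_r(\mu_r,\chi_rg)\Big)^2\le C_0\En(g,g)\sum_rG_N(\mu_r,\mu_r).
\]
This says that the joint covariance of the vertex values in the annuli is at most $C_0$ times its block diagonal part. By the Gaussian H\"older inequality \cite[Theorem 1]{CDP}, it follows that $\EE\prod_rF_r\le\prod_r(\EE F_r^{C_0})^{1/C_0}$ for nonnegative functions $F_r$ of the respective blocks.

Given the vertex values, the scales are independent. So any $j$ given scales all fail to be good with probability at most $p^{j/C_0}$. For small $p$, at least half of the scales are therefore good, except with probability $2^np^{n/(2C_0)}\le\zeta^{d+1}$. With probability $1-O(\zeta)$ this holds at all points $x$ of a $\zeta$-net of $\Lambda_{R+1}$.

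\step{3}{Hitting}
Let $\zeta$ be small compared with $\eps^2$, and let the walk start within $\zeta$ of $\CC$. Choose a net point $x$ within $\zeta$ of the starting point. Then $\CC$ crosses all the annuli around $x$. At a good scale, $\CC\cap\Lambda(x,2r)$ has capacity at least $vr^{2\alpha}$. So between its exits from $\Lambda(x,2r)$ and $\Lambda(x,8r)$, the walk hits $\CC$ with conditional probability at least $cv$. Thus $\pi_N(\zeta)\le(1-cv)^{n/2}$.
\end{proof}

Number the members of $\Gamma_N^{\eps,R}$ in a uniformly random order. By Skorokhod's theorem we can couple the fields so that the numbered families converge a.s.

\begin{lemma}\label{lem:Phi}
Fix $a$ and $\theta$. In this coupling, if $(K_N,A_N)$ is a pair of members converging to $(K,A)$, then $\Phi_N(K_N,A_N;f)\to\Phi^\sigma_{a,\theta}(K,A;f)$ in probability.
\end{lemma}

\begin{proof}
Fix $y\notin K\cup A$. Let $S_N$ be $K_N$ or $K_N\cup A_N$, with limit $S$. Couple walks started near $y$ with a Brownian motion so that they converge locally uniformly. By transience we may work on a bounded time interval.

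For large $N$, the first time at which the walk is within $\zeta$ of $S_N$ lies between the Brownian hitting times of the $2\zeta$-neighborhood of $S$ and of $S$. The former tends to the latter as $\zeta\to0$. By Lemma \ref{lem:hit} and the strong Markov property, the walk then hits $S_N$ before moving $\sqrt\zeta$, with high probability. So the hitting times and hitting points converge in probability.

It follows that $u_N\to u$ and $q_N\to q$ at $y$. The summands of $\Phi_N$ are at most $C\mu(y)/\theta$, and $K\cup A$ has zero Lebesgue measure. We conclude by dominated convergence.
\end{proof}

\subsection{Short gaps are rarely seen}

Let $S_K$ be the set of vertices at which $K$ has a gap shorter than $N^{1/4}$. Off $S_K$ we have $k_K\le2dN^{-1/4}$.

\begin{lemma}\label{lem:gaps}
Let $z,z'\in\Lambda_R$ and $K=\CC(z')$. Then $\EE[\omega_z(S_K);\ K\in\Gamma_N^{\eps,R}]\le CN^{-\alpha-1/4}$.
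\end{lemma}

\begin{proof}
Fix $e=(x,y)$ and put $b=N^{2\alpha}\ge N$. Reveal the cluster $K^e$ of $z'$ in the cable system with the interior of $e$ removed. The edge $e$ carries a gap of $K$ at $y$ exactly when $x\in K^e$, $y\notin K^e$ and $e$ is closed. In that case $K$ and $K^e$ agree off $e$.

Suppose that $x\in K^e$ and $y\notin K^e$. Let $g$ be the resistance from $y$ to $K^e\cup\{\infty\}$ off $e$. The field on $e$ is then the initial part of a Brownian bridge from $\varphi_x$ to $0$ of duration $b+g$. Given that $e$ is closed, the gap length $\varrho$ thus has density proportional to
\[
(b-\varrho)^{-3/2}\exp\Big(-\frac{\varphi_x^2}{2(b-\varrho)}\Big)(g+\varrho)^{-1/2}.
\]
If $\varphi_x^2\le b\log^2N$, the first two factors vary by a bounded factor on $[0,b/\log^2N]$. So $\varrho<N^{1/4}$ has conditional probability at most $C(N^{1/4}b^{-1}\log^2N)^{1/2}\le CN^{-1/4}$.

Let $\omega^\circ(y)$ be the sum, over the neighbors of $z$, of the probability of reaching $y$ before $K$. It is determined by $K^e$, and $\omega_z(y)\le\omega^\circ(y)\le2d\,\omega_z(y)$. Multiply the last bound by $\omega^\circ(y)\one\{K\in\Gamma_N^{\eps,R}\}$, take expectations and sum over $e$. The result is at most $CN^{-1/4}\PP[K\in\Gamma_N^{\eps,R}]\le CN^{-\alpha-1/4}$. The event that $\varphi_x^2>b\log^2N$ for some $x\in\Lambda_R$ has negligible probability.
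\end{proof}

\subsection{Approximating the rates}

\begin{lemma}\label{lem:approx}
With maxima over distinct $K,A\in\Gamma_N^{\eps,R}$, we have $\max\beta_N(K,A)\to0$ in probability, and for every $\eta>0$,
\[
\lim_{a\to\infty}\limsup_{\theta\to0}\limsup_{N\to\infty}\PP\big[\max|\lambda_N(K,A;f)-\Phi_N(K,A;f)|>\eta\big]=0 .
\]
\end{lemma}

\begin{proof}
Let $\eta\le1$. In the first two steps we fix an obstacle $K\subset\Lambda_R$ and a vertex $z\notin K$ with $k_K(z)=0$. We work under $\PP_K$ with $A=\CC(z)$, and compare both $\lambda_N$ and $\Phi_N$ with
\[
\nu=\sum_{y\in A}\mu(y)|\varphi_y|.
\]

\step{1}{From $\lambda_N$ to $\nu$}
Let $\mu'=fk_K-\mu$, so that $|\lambda_N-\nu|=|M_\infty(\mu')|$. Let $G^a$ denote Green functions with additional killing at rate $a\sigma^2$. By the Feynman--Kac formula, $G_K\mu'=G_K^a(fk_K)$, and both equal $u_N$ at the vertices.

The quantity $Q_\infty(\mu')$ is the least energy of a function that vanishes on $K$ and equals $G_K\mu'$ on $A$. Adding the killing term to the energy increases this minimum. Therefore
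\[
Q_\infty(\mu')\le(G^a_K-G^a_{K\cup A})(fk_K,fk_K)\le C\,\nn_K[e^{-caH_K};\ X\text{ hits }A].
\]

We split the right-hand side according to the span. Let $r=2^i/N$ with $i\ge0$, let $B$ be an $r$-cell, and let $B^+$ be its $2r$-neighborhood. By \eqref{eq:QS} and Lemma \ref{lem:span}, the paths from $B$ with span in $[r,2r)$ contribute at most $Q(B^+)\wedge Cr^{2\alpha}e^{-cr\sqrt a}$. By Lemma \ref{lem:mart}(iii), the expected sum over cells and scales is at most
\[
CN^{-\alpha}\sum_rr^\alpha e^{-cr\sqrt a}\sum_B\omega_z(B^+)\le CN^{-\alpha}a^{-\alpha/2}.
\]
The mass $m_0$ of the paths of span zero that hit $A$ is at most $Q(S_K)+\sum_{y\notin S_K}Q(\{y\})\wedge k_K(y)$. Also $\beta_N\le2d\,m_0$. By the same lemma,
\begin{equation}\label{eq:m0}
\EE_K[1\wedge\beta_N]\le2d\,\EE_K[1\wedge m_0]\le CN^{-\alpha}\big(\omega_z(S_K)+N^{-1/8}\big).
\end{equation}
Lemma \ref{lem:mart}(ii) now gives
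\begin{equation}\label{eq:first}
\PP_K[|\lambda_N-\nu|>\eta]\le C\eta^{-2}N^{-\alpha}\big(a^{-\alpha/2}+\omega_z(S_K)+N^{-1/8}\big).
\end{equation}

\step{2}{From $\nu$ to $\Phi_N$}
Let $M_t(y),Q_t(y),W_t(y)$ be the processes of Section \ref{sec:mart} for the unit mass at $y$, with parameter $\theta_y$. Put
\[
Y_t=\sum_y\mu(y)\Big(|M_t(y)|-\frac{1-W_t(y)}{\theta_y}\Big).
\]
Then $dY_t=\operatorname{sgn}(\varphi_z)\sum_y\mu(y)(1-W_t(y))\,dM_t(y)$. The covariation of $M(y)$ and $M(y')$ is increasing and at most $G_N(y,y')$. Moreover,
\[
Q_0(y)^{1/2}=P_y[X\text{ hits }z\text{ before }K]\,G_K(z,z)^{1/2}\le CN^{-\alpha}G_N(y,z).
\]
Since $0\le W\le1$, Doob's inequality and Lemma \ref{lem:mart}(i) give $\EE_K\sup_t(1-W_t(y))^2\le4\theta_yQ_0(y)^{1/2}$. Using $\sup G_N\mu\le C_a$, we obtain
\[
\EE_K(Y_\infty-Y_0)^2\le C\theta N^{-\alpha}\sum_{y,y'}\mu(y)\mu(y')G_N(y,y')G_N(y,z)\le C_a\theta N^{-\alpha}.
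\]
At time $0$, the bracket in the definition of $Y$ is at most $\theta_y(M_0(y)^2+Q_0(y))/2$ in absolute value. Hence
\[
\EE_K|Y_0|\le C\theta N^{-2\alpha}\sum_y\mu(y)G_N(y,z)^2\le C_a\theta N^{-\alpha},
\]
because the last sum is $O(1)$, $O(\log N)$ and $O(N)$ for $d=3,4,5$, respectively.

At time $\infty$ we have $M_\infty(y)=\varphi_y\one_{y\in A}$ and $Q_\infty(y)=q_N(y)$. So $|Y_\infty-(\nu-\Phi_N)|\le C\mu(A)/\theta$, and $\EE_K\mu(A)\le C_aN^{-2\alpha}$ by \eqref{eq:2pt}. Altogether,
\begin{equation}\label{eq:second}
\PP_K[|\nu-\Phi_N|>\eta]\le C_a\eta^{-2}N^{-\alpha}\big(\theta+N^{-\alpha}/\theta\big).
\end{equation}

\step{3}{All pairs of clusters}
Apply Lemma \ref{lem:root} with roots $z',z$, and condition on $K=\CC(z')$. This cluster belongs to $\Gamma_N^{\eps,R}$ with probability at most $CN^{-\alpha}$. By \eqref{eq:2pt}, the expected number of $z\in\Lambda_R$ with $k_K(z)>0$ is $O(N^{d-2\alpha})$. Each of them has a cluster of diameter larger than $\eps$ with conditional probability $O(N^{-\alpha})$. These roots therefore contribute $O(N^{-\alpha})$ to the bound in Lemma \ref{lem:root}.

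For the other roots use \eqref{eq:first}, \eqref{eq:second} and Lemma \ref{lem:gaps}. As $N\to\infty$, their contribution is at most $\eta^{-2}(Ca^{-\alpha/2}+C_a\theta)+o(1)$. This proves the second assertion. The first follows in the same way from \eqref{eq:m0}.
\end{proof}

\begin{proof}[Proof of Propositions \ref{prop:contact} and \ref{prop:w}]
\step{1}{The measures}
Work in the coupling of Lemma \ref{lem:Phi}, and write $\CC_i^N\to\CC_i$ for the numbered clusters. By Lemmas \ref{lem:Phi} and \ref{lem:approx}, the sequence $\lambda_N(\CC_i^N,\CC_j^N;f)$ is Cauchy in probability. Its limit is approximated by $\Phi^\sigma_{a,\theta}(\CC_i,\CC_j;f)$ in the sense of \eqref{eq:iter}.

The $\lambda_N$ are positive measures on $\overline{\Lambda_R}$, so they converge weakly in probability. The limit is carried by $\CC_i\cap\CC_j$. A diagonal argument gives a deterministic sequence $(a_n,\theta_n)$ along which $\Phi_{a_n,\theta_n}$ converges a.s., for all pairs in $\Gamma$ and all $f$ in a countable dense set. So the limit is a measurable function $\lambda(\CC_i,\CC_j)$ of the pair, and does not depend on $\eps,R$. Since $\lambda_N$ does not involve $\sigma$, we have also shown that
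\begin{equation}\label{eq:sigma}
\text{\eqref{eq:iter} holds with $\Phi^\sigma_{a,\theta}$ in place of $\Phi_{a,\theta}$, for the same $\lambda$.}
\end{equation}

\step{2}{The weights}
Condition on the vertex values, the set of closed edges and the numbering. For $i<j$, condition also on the zero nearest to $\CC_i^N$ on each edge from $\CC_i^N$ to $\CC_j^N$. By Lemma \ref{lem:edge}(ii), the conditional probability that $w_N(\CC_i^N,\CC_j^N)>t_{ij}$ for all $i<j$ is
\[
\exp\Big(-\sum_{i<j}\Big(t_{ij}\lambda_N(\CC_i^N,\CC_j^N;1)+\tfrac12t_{ij}^2\,\beta_N(\CC_i^N,\CC_j^N)\Big)\Big).
\]
Since $\beta_N\to0$, the weights converge jointly with the clusters to conditionally independent exponential variables. Their rates are the masses of the $\lambda(\CC_i,\CC_j)$.

\step{3}{Symmetry}
Consider the event that $L_e$ exceeds the value of $f$ at the midpoint of $e$, for every edge $e$ between $\CC_1^N$ and $\CC_2^N$. Compute its conditional probability as in Step 2, once with each orientation. In the limit,
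\[
\EE\big[\Psi\,e^{-\int f\,d\lambda(\CC_1,\CC_2)}\big]=\EE\big[\Psi\,e^{-\int f\,d\lambda(\CC_2,\CC_1)}\big]
\]
for every bounded continuous function $\Psi$ of the numbered family. Both exponentials are functions of that family, so they agree a.s. This completes the proof of both propositions.
\end{proof}

\section{M\"obius covariance}\label{sec:mob}

\begin{proof}[Proof of Theorem \ref{thm:mob}]
\step{1}{Change of variables}
Let $\sigma_0=|\psi'|$, and let $p$ be the pole of $\psi$, if there is one. By translation invariance, a.s.\ no cluster contains $p$. So it suffices to treat pairs $K,A\in\Gamma^{\eps,R}$ at distance more than a fixed $\zeta>0$ from $p$. Put $U=\Lambda_{R+1}\setminus\overline{\Lambda(p,\zeta/2)}$.

Let $f'\ge0$ be bounded and continuous, and let $u',q'$ be the functions in the definition of $\Phi_{a,\theta}(\psi K,\psi A;f')$. Green functions satisfy
\[
G_{\psi K}(\psi x,\psi y)=\sigma_0(x)^{-\alpha}\sigma_0(y)^{-\alpha}G_K(x,y),
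\]
so $q'\circ\psi=\sigma_0^{-2\alpha}q$. The Kelvin transform $u_0=\sigma_0^\alpha\,u'\circ\psi$ solves $\Delta u_0=a\sigma_0^2u_0$ in $U\setminus K$. At regular points of $K$ its boundary values are $\sigma_0^\alpha f'\circ\psi$.

Choose $\sigma$ and $f$ as in Section \ref{sec:contact}, equal on $U$ to $\sigma_0$ and $\sigma_0^\alpha f'\circ\psi$. Since $d-\alpha=2+\alpha$, the part of the integral $\Phi_{a,\theta}(\psi K,\psi A;f')$ over $\psi(U)$ equals
\[
\int_{U\setminus(K\cup A)}a\,\sigma(y)^2u_0(y)\,\frac{1-e^{-\theta_y^2q(y)/2}}{\theta_y}\,dy .
\]
This is the part of $\Phi^\sigma_{a,\theta}(K,A;f)$ over $U$, with $u_0$ in place of $u$.

\step{2}{The errors}
The function $q$ is bounded off $U$, and $q'$ is bounded off $\psi(U)$. So for fixed $a$ the omitted parts of both integrals are $O(\theta)$.

The functions $u$ and $u_0$ are bounded solutions of the same equation in $U\setminus K$, with the same boundary values on $K$. Both are at most $Ce^{-c\sqrt a}$ on $\partial U$. Hence $|u-u_0|\le Ce^{-c\sqrt a}$ in $U\setminus K$, and replacing $u_0$ by $u$ costs at most $Cae^{-c\sqrt a}I_\theta$, where
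\[
I_\theta=\int_{U\setminus(K\cup A)}\theta_y^{-1}\big(1-e^{-\theta_y^2q(y)/2}\big)\,dy .
\]
The set $K$ is not polar, by Theorem \ref{thm:thick} and the convergence of hitting times in the proof of Lemma \ref{lem:Phi}. So for each fixed $a_0$ we have $I_\theta\le C(K,a_0)\,\Phi^\sigma_{a_0,\theta}(K,A;1)$. By \eqref{eq:sigma}, $I_\theta$ is therefore tight as $\theta\to0$. The errors thus vanish in probability as $\theta\to0$ and then $a\to\infty$.

\step{3}{Conclusion}
The family $\psi\Gamma$ has the law of $\Gamma$. Apply \eqref{eq:iter} to $\psi\Gamma$ and \eqref{eq:sigma} to $\Gamma$. We get that a.s.
\[
\int f'\,d\lambda(\psi K,\psi A)=\int|\psi'|^\alpha\,f'\circ\psi\;d\lambda(K,A),
\]
which is the first assertion. It follows that $(x,t)\mapsto(\psi(x),|\psi'(x)|^{-\alpha}t)$ sends the Poisson processes of Definition \ref{def:D} for $\Gamma$ to those for $\psi\Gamma$. This gives the second assertion.
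\end{proof}

\end{document}
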